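\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{df}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ad}{\mathbb A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
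\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bt}{\mathbf t}
\newcommand{\frakn}{\mathfrak n}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\tG}{\widetilde G}
\newcommand{\Ubar}{\overline U}
\newcommand{\eps}{\varepsilon}

\title[Galois representations on eigenvarieties for $\GL_n$]{The Galois representations on eigenvarieties for $\GL_n$ are trianguline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hansen's conjecture that the Galois representation at every point of the eigenvariety for $\GL_n$ over a totally real field is trianguline at $p$, with the predicted crystalline periods. The same holds over a CM field that is split over its totally real subfield at all $p$-adic places. Nothing is assumed about the weight or the residual representation. The proof transfers points of the eigenvariety to cuspidal families on $\Sp_{2n}$ or $U(n,n)$, by finding the overconvergent cohomology of $\GL_n$ in the toroidal boundary of higher Coleman theory.
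\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Fix a prime $p$ and an integer $n\ge1$. Throughout, $F$ is either a totally real field, or a CM field in which every $p$-adic place of the maximal totally real subfield $F^+$ splits. Put $G=\Res_{F/\QQ}\GL_n$, with diagonal torus $T$.

A $p$-adic character $\lambda$ of $T(\ZZ_p)$ induces a Banach representation $\Ind_\lambda$ of an Iwahori subgroup. Its dual is the distribution module of Ash and Stevens \cite{AS}. Consider the cohomology of a locally symmetric space $X_K$ for $G$ with coefficients in $\Ind_\lambda$, in all degrees, with or without compact supports. The finite slope systems of Hecke eigenvalues that occur in it, as $\lambda$ varies, are the points of the eigenvariety $\sE$ \cite{Han17}.

To a point $x\in\sE$, the work of Scholze \cite{Sch15} attaches a semisimple representation $\rho_x:\Gal_F\to\GL_n(\overline\QQ_p)$, determined by the eigenvalues away from $p$. At a place $v\mid p$, the weight of $x$ and its $U_p$-eigenvalues are recorded by characters $\delta_{v,1},\dots,\delta_{v,n}$ of $F_v^\times$; see \eqref{delta}. Our main theorem says that these characters control $\rho_x$ at $v$.

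\begin{thm}\label{main}
Let $x$ be any point of $\sE$ and let $v\mid p$. Then $\rho_x|_{\Gal_{F_v}}$ is trianguline. It has a triangulation with parameter $(\delta'_1,\dots,\delta'_n)$ such that
\[
\delta_{v,1}\cdots\delta_{v,i}=\delta'_1\cdots\delta'_i\prod_{\tau:F_v\to\overline\QQ_p}\tau^{k_{\tau,i}},\qquad k_{\tau,i}\in\ZZ_{\ge0},
\]
for $1\le i\le n$, and its Sen weights are the weights of $\delta_{v,1},\dots,\delta_{v,n}$.
\end{thm}

The exponents $k_{\tau,i}$ cannot be dropped, as they are already nonzero at the critical points of the eigencurve.

\begin{cor}\label{periods}
Let $\varpi$ be a uniformizer of $F_v$, and let $f$ be the residue degree of $F_v$ over $\QQ_p$.
\begin{enumerate}
\item Let $\psi_i$ be the character that is trivial on $\varpi$ and equals $\delta_{v,1}\cdots\delta_{v,i}$ on units. Then
\[
D^+_{\mathrm{cris}}\bigl(\textstyle\bigwedge^i\rho_x|_{\Gal_{F_v}}\otimes\psi_i^{-1}\bigr)^{\varphi^f=(\delta_{v,1}\cdots\delta_{v,i})(\varpi)}\ne0\qquad(1\le i\le n).
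\]
\item If all $\delta_{v,i}(\varpi)$ are $p$-adic units, then $\rho_x|_{\Gal_{F_v}}$ is upper triangular with diagonal $\delta_{v,1},\dots,\delta_{v,n}$.
\end{enumerate}
\end{cor}

Triangulinity and the periods in (1) make up part (iii) of Hansen's Conjecture 1.2.2 in \cite{Han17}. Parts (i) and (ii), the existence and oddness of $\rho_x$, follow from \cite{Sch15,JN19,CLH16}. So the conjecture holds for our fields $F$; Remark \ref{conventions} compares the conventions. Hansen pointed out that part (iii) looked difficult even for $\GL_3$ over $\QQ$. The known method \cite{Kis03,BC09,KPX14,Liu15} interpolates from classical points, and these are not expected to be Zariski dense in $\sE$.

We find the missing classical points on a larger group. Let $\tG$ be $\Sp_{2n}$ over $F$ if $F$ is totally real, and $U(n,n)$ over $F^+$ otherwise. Then $G$ is the Levi factor of the Siegel parabolic $P\subset\tG$. For each Kostant representative $w\in W^P$, parabolic induction turns $x$ into a system of eigenvalues $\Eis_w(x)$ for $\tG$.

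\begin{thm}\label{transfer}
Suppose that $n\ge3$, or that $n=2$ and $F$ is CM. Let $x\in\sE$ be a point that does not occur in the cohomology of the Borel--Serre boundary of $X_K$. Then, for some $w\in W^P$, the system $\Eis_w(x)$ lies on an irreducible component of the eigenvariety of $\tG$ that has the dimension of weight space and in which classical cuspidal points are Zariski dense.
\end{thm}

The proof of Theorem \ref{transfer} uses coherent cohomology of a Shimura variety for $\tG$. For each $w$, Boxer and Pilloni \cite{BP} construct local cohomology groups $H^i_w$ and $H^i_{w,\cusp}$ that vary over weight space. Put $q=l(w)$. On finite slope parts, the first groups vanish for $i<q$ and the second vanish for $i>q$. Hence there is an exact sequence
\[
H^q_{w,\cusp}\to H^q_w\to H^q_{w,\partial}\to0
\]
whose middle term is torsion-free over weight space. The last term is cohomology of the toroidal boundary. In \S\ref{ct} we show that compactly supported overconvergent classes on $X_K$ give classes on this boundary, in the same degree.

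Now restrict to a line in weight space, with parameter $s$, and take a class on $X_K$ of degree $q$ that is killed by $s$. It lifts to $E\in H^q_w$. Then $sE$ is nonzero and cuspidal. Since $q$ is the top degree of cuspidal cohomology, $sE$ deforms over all of weight space. The units of $F$ allow us to put the torsion class in a degree that is the length of some $w$, however $p$ decomposes in $F^+$.

Points in the Borel--Serre boundary are treated by induction on $n$. For this we show in Theorem \ref{boundary} that they come from eigenvarieties of Levi subgroups, up to a shift by positive roots. This is a statement about the cohomology of $\Ind_\lambda$ under a unipotent radical.

The problem of relating the eigenvarieties of $\GL_n$ and $U(n,n)$ is the motivation of Fu \cite{Fu}, who constructs a Kostant summand in the unipotent cohomology of distribution modules. The closest earlier result is due to McDonald \cite{McD25}. He proves triangulinity, the formula for the Sen weights, and a transfer to $U(n,n)$ for the eigenvarieties built from completed cohomology in \cite{Fu21}. He assumes that $F$ contains an imaginary quadratic field in which $p$ splits, and that $\overline\rho_x$ is absolutely irreducible and decomposed generic. His argument adapts the degree shifting of \cite[\S5]{ACC} and rests on the vanishing theorem of Caraiani and Scholze \cite{CS24}. We do not use that theorem, which is why we need no residual hypothesis and can treat totally real fields.

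For classical cuspidal representations over CM fields, compatibility at $p$ up to semisimplification is proved without residual hypotheses in \cite{AHTW}. Infinitesimal characters in completed cohomology over CM fields are studied in \cite{IM26}.

Several ideas below come from elsewhere. The cohomology of $\GL_n$ appears in the toroidal boundary in \cite{HZ94} and \cite{HLTT}. Separating summands by a generic twist is taken from \cite{HLTT,Sch15}, and using the centre to change the degree from \cite{ACC}.

Our main external inputs are \cite{BP} and \cite{KPX14}; what we need from them is stated in Theorems \ref{BPthm} and \ref{KPX}. Like \cite{Sch15}, we use the endoscopic classification \cite{Art13,Mok15}. Its formerly outstanding ingredients are supplied by the preprints \cite{AGIKMS,HD26}.

\section{Notation}\label{notation}

Put $d=[F^+:\QQ]$, and let $c$ be complex conjugation on $F$. We fix an isomorphism $\overline\QQ_p\simeq\mathbb C$. Coefficients lie in a finite extension $k/\QQ_p$ that contains all conjugates of $F$ and is enlarged whenever convenient. Class field theory sends uniformizers to geometric Frobenius elements, and $\eps$ is the cyclotomic character.

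For $v\mid p$, the weights $\wt_\tau(\delta)$ of a continuous character $\delta$ of $F_v^\times$ are defined by writing its derivative as $\sum_\tau\wt_\tau(\delta)\tau$. We call $\delta$ \emph{algebraic} if $\delta=\prod\tau^{k_\tau}$ with $k_\tau\in\ZZ$, and \emph{effective} if moreover all $k_\tau\ge0$. Let $\cR$ be the Robba ring, $\bt\in\cR$ Fontaine's period, and $\cR(\delta)$ the $(\varphi,\Gamma)$-module of rank one attached to $\delta$. We normalize Sen weights so that those of $\cR(\delta)$ are the $\wt_\tau(\delta)$. The nonzero submodules of $\cR(\delta)$ are the $\cR(\delta\eta)$ with $\eta$ effective \cite[\S6.2]{KPX14}. We write $\bD(\rho)$ for the $(\varphi,\Gamma)$-module of a representation $\rho$ of $\Gal_{F_v}$.

We view $\tG$ as a group over $\QQ$. It is the isometry group of the alternating or skew-Hermitian form on $F^{2n}$ with matrix $\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$, where $\Psi$ is the antidiagonal permutation matrix. The parabolic $P$ stabilizes the span of the first $n$ basis vectors. The action on this span identifies the Levi factor with $G$.

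The letter $H$ denotes $\tG$ or a product of groups $\Res_{F/\QQ}\GL_m$. By our assumption on $F$, the group $H(\QQ_p)$ is a product of split groups over $p$-adic fields. Let $W$ be the product of their Weyl groups. Let $T$ be the diagonal torus, and $U,\Ubar$ the upper and lower unipotent subgroups. Roots, the half sum $\varrho$ of the positive roots, and the length $l(w)$ refer to the absolute root system. Thus $l(w)=\sum_v[F_v:\QQ_p]\,l(w_v)$, summed over the factors.

We write characters of $T$ additively or multiplicatively as convenient, and put $(w\chi)(t)=\chi(w^{-1}tw)$. Let $T^+$, resp.\ $T^{++}$, be the set of $t\in T(\QQ_p)$ with $|\alpha(t)|\le1$, resp.\ $|\alpha(t)|<1$, for all $\alpha>0$.

For a standard parabolic $Q=MN$, let $W^Q$ be the set of $w\in W$ with $w^{-1}\alpha>0$ for all positive roots $\alpha$ of $M$. Write $\varrho=\varrho_M+\varrho_N$. For $w\in W^Q$, let $\sigma_w$ be the sum of the roots $\alpha$ of $N$ with $w^{-1}\alpha>0$. It is defined over $\QQ_p$, and
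\begin{equation}\label{sigma}
\sigma_w=w\varrho-\varrho_M+\varrho_N.
\end{equation}

\section{Overconvergent cohomology}\label{oc}

A subgroup $K_p\subset H(\ZZ_p)$ is of \emph{Iwahori type} if it consists of the matrices that are upper triangular modulo a given positive power of each prime above $p$. The largest one is the Iwahori subgroup $I$. Put $\Delta=K_pT^+K_p$.

Let $A$ be an affinoid algebra and $\lambda:T(\QQ_p)\to A^\times$ a continuous character. It extends analytically to $T(\QQ_p)\mathbf T$ for a small open affinoid subgroup $\mathbf T\subset T^\an$. A \emph{domain} is an affinoid neighbourhood $Y$ of $1$ in $\Ubar^\an$ such that $YT(\QQ_p)\mathbf TU^\an$ is stable under left multiplication by $\Delta^{-1}$. An example, for $s\gg0$, is the set of points congruent modulo $p^s$ to an element of $K_p\cap\Ubar$. Define
\[
\Ind_\lambda(Y)=\{f:YT(\QQ_p)\mathbf TU^\an\to A\text{ analytic}\mid f(ytu)=\lambda(t)^{-1}f(y)\},
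\]
with $\Delta$ acting by $(\gamma f)(g)=f(\gamma^{-1}g)$. As a Banach module this is $\sO(Y)\widehat\otimes A$. We abbreviate it to $\Ind_\lambda$ or $\Ind_A$. If $\lambda$ is algebraic and antidominant, it contains the algebraic representation of lowest weight $\lambda$.

Let $K=K^pK_p$, where $K^p$ is a principal congruence subgroup of level at least $3$ and prime to $p$. This loses nothing, because pullback to a smaller level is injective. Let $K_\infty$ be the product of a maximal compact subgroup of $H(\RR)$ with the identity component of the real points of the $\QQ$-split centre. Put $X_K=H(\QQ)\backslash H(\Ad)/K_\infty K$.

A $\Delta$-module defines a local system on $X_K$, whose sections satisfy $\phi(gk)=k_p^{-1}\phi(g)$. For $t\in T^+$ we have the operator
\begin{equation}\label{Ut}
(U_t\phi)(g)=\sum_{u\in U(\ZZ_p)/tU(\ZZ_p)t^{-1}}ut\cdot\phi(gut).
\end{equation}
Let $\TT_H$ be generated by the $U_t$ and the spherical Hecke algebras outside a finite set of places.

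A \emph{system} is a triple $x=(\theta,a,\lambda)$ of $k$-valued characters. Here $\theta$ is a character of the spherical algebra, $a$ is a character of $T(\QQ_p)/T(\ZZ_p)$ giving the eigenvalues of the $U_t$, and $\lambda$ is a weight. Multiplying $\lambda$ by an unramified character rescales the $U_t$, so we identify systems with the same $\theta$, $\lambda|_{T(\ZZ_p)}$ and $a\lambda^{-1}$. Slopes are valuations of $a\lambda^{-1}$. For a family of weights through $\lambda$, the system $x$ defines a maximal ideal of $\TT_H\otimes A$, and a subscript $x$ denotes localization there. We say that $x$ \emph{occurs} in a module if this localization is nonzero.

\begin{lem}\label{shrink}
The localizations $H^*(X_K,\Ind_A(Y))_x$ do not depend on $K_p$ or $Y$. The same holds for cohomology with compact supports and for the cohomology of the boundary.
\end{lem}

\begin{proof}
Let $K_p'\subset K_p$ and $Y'\subset Y$. Choose $t\in T^{++}$ with $t^{-1}Yt\subset Y'$ and $t^{-1}(K_p\cap\Ubar)t\subset K'_p$. Formula \eqref{Ut} maps cochains for $(K_p',Y')$ to cochains for $(K_p,Y)$. Its composite with restriction, in either order, is $U_t$. This is invertible after localization.
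\end{proof}

We use the following standard facts \cite{AS,Urb11,Han17}. Slope decompositions exist locally on weight space, and the parts of bounded slope are finite $A$-modules. Affinoids of weights will always be taken small enough for this. The systems occurring in $H^*(X_K,\Ind_\lambda)$ or $H_c^*(X_K,\Ind_\lambda)$ are the points of a rigid space $\sE_H$ over the space $\sW$ of characters of $T(\ZZ_p)$. We put $\sE=\sE_G$. The \emph{boundary points}, which occur in $H^*(\partial X_K,\Ind_\lambda)$, form a Zariski closed subset.

An algebraic weight is \emph{$R$-regular} if $\langle\lambda,\alpha^\vee\rangle\le-R$ for all $\alpha>0$. Let $\lambda$ be the product of such a weight and a character of finite order. The control theorem says that the cohomology of slope at most $h$ is classical when $R$ is large in terms of $h$.

Finally, let $Z$ be an irreducible component of an eigenvariety over an open polydisc $\sV$ of weights, with $\dim Z=\dim\sV$. Its image contains a nonempty Zariski open subset of every sufficiently large closed polydisc in $\sV$. Each point of $Z$ has an affinoid neighbourhood whose irreducible components are finite and surjective over a polydisc in $\sV$ \cite[\S6.4]{Che04}.

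\begin{df}\label{cuspfam}
A \emph{cuspidal family} is an irreducible closed subspace $Z\subset\sE_H$ containing a nonempty affinoid open in which, for every $R$, the systems coming from classical cuspidal cohomology of $R$-regular algebraic weight are Zariski dense. For $H=G$ we allow these weights to be multiplied by characters of finite order.
\end{df}

\subsection*{Parameters}
For a system $x$ for $G$, put
\begin{equation}\label{delta}
\delta_x=a\lambda^{-1}\cdot(1,\eps^{-1},\dots,\eps^{1-n}).
\end{equation}
Its component at $v\mid p$ is $\delta_{x,v}=(\delta_{v,1},\dots,\delta_{v,n})$. A Galois representation \emph{matches} $x$ if its Frobenius eigenvalues at each good place $u$ are the Satake parameters of $\theta$ multiplied by $(\mathrm Nu)^{(n-1)/2}$.

For unitary $\tG$ we use the same definitions with $2n$ in place of $n$, after base change to $F$. For symplectic $\tG$, write $(\delta_1,\dots,\delta_n)$ for the component of $a\lambda^{-1}\cdot(\eps^n,\dots,\eps)$ at $v$, and put
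\[
\delta_{x,v}=(\delta_1,\dots,\delta_n,1,\delta_n^{-1},\dots,\delta_1^{-1}).
\]
Matching then refers to the Satake parameters in $\mathrm{SO}_{2n+1}\subset\GL_{2n+1}$.

Let $\eta$ be a continuous character of $F^\times F_\infty^\times\backslash\Ad_F^\times$ that is unramified outside $p$. Multiplication by $\eta\circ\det$ identifies the cohomology of weight $\lambda$ with that of weight $\lambda\cdot(\eta_p\circ\det)^{-1}$. This gives an automorphism $x\mapsto x\otimes\eta$ of $\sE$ that preserves boundary points. It multiplies $\rho_x$ by $\eta$ and each $\delta_{v,i}$ by $\eta_v$.

\begin{lem}\label{units}
Let $H=G$, and suppose that $\lambda:T(\QQ_p)\to A^\times$ is trivial on the central subgroup $\mathcal O_F^\times\cap K$. There is a graded $\TT_G\otimes A$-module $\mathcal H^*$ such that
\[
H^*(X_K,\Ind_A)\simeq\mathcal H^*\otimes_k\textstyle\bigwedge^*k^{d-1}.
\]
\end{lem}

\begin{proof}
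Let $X'_K$ be the quotient of $X_K$ by the centre of $G(\RR)$. Since $K$ is neat, $X_K\to X'_K$ is a bundle of tori of dimension $d-1$, with fundamental group $\mathcal O_F^\times\cap K$. The local system descends to $X'_K$. Let $\mathcal H^*$ be its cohomology there.

Choose a homomorphism $F^\times\to\QQ^{d-1}$ inducing an isomorphism on $\mathcal O_F^\times\otimes\QQ$. Composing with the determinant gives $d-1$ classes in $H^1(G(\QQ),\QQ)$, and hence in $H^1(X_K,\QQ)$. Their exterior products restrict to a basis of the cohomology of each fibre. They are invariant under $G(\Ad_f)$, so cup product with them commutes with $\TT_G$. Now apply the Leray--Hirsch theorem.
\end{proof}

\subsection*{Eisenstein systems}
Let $Q=MN\subset H$ and $w\in W^Q$. Define $\TT_H\to\TT_M$ by the unnormalized Satake transform on spherical operators, and by
\begin{equation}\label{heckemap}
U_t\longmapsto|\sigma_w(t')|_p^{-1}\,U_{t'},\qquad t'=wtw^{-1}.
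\end{equation}
For a system $y$ for $M$ of weight $\mu$, let $\Eis_w(y)$ be its pullback to $\TT_H$, with weight $w^{-1}(\mu\sigma_w)$. By \eqref{sigma}, and since $\eps(z)=z|z|_p$ on $\QQ_p^\times$, the parameters are as follows. A \emph{shuffle} of several lists merges them and preserves the order within each.

Let $H=G$, let $M$ have blocks of sizes $n_1,\dots,n_r$, and put $m_j=n_{j+1}+\dots+n_r$. Write $y=(y_j)$. Then the parameter of $\Eis_w(y)$ at $v$ is a shuffle of the lists $\delta_{y_j,v}\,\eps^{-m_j}$. If $\rho_j$ matches $y_j$, then $\bigoplus\rho_j\eps^{-m_j}$ matches $\Eis_w(y)$.

Let $H=\tG$ and $Q=P$, and suppose that $\rho$ matches $y$. Then $\Eis_w(y)$ is matched by
\begin{equation}\label{rhotilde}
\rho\eps^{-1}\oplus1\oplus\rho^\vee\eps\qquad\text{or}\qquad\rho\eps^{-n}\oplus\rho^{c,\vee}\eps^{1-n}
\end{equation}
in the symplectic or unitary case respectively. Its parameter at $v$ is a shuffle of the corresponding lists:
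\begin{equation}\label{deltatilde}
(\delta_{v,i}\eps^{-1})_i,\ (1),\ (\delta_{v,n+1-i}^{-1}\eps)_i\qquad\text{or}\qquad(\delta_{v,i}\eps^{-n})_i,\ (\delta_{v^c,n+1-i}^{-1}\eps^{1-n})_i.
\end{equation}

The next lemma will produce \eqref{heckemap} on both the Borel--Serre and the toroidal boundary.

\begin{lem}\label{orbits}
Let $w\in W^Q$, $t\in T^+$ and $u\in U(\ZZ_p)$. Then $wut\in Q(\QQ_p)w'I$ for some $w'\le w$ in $W^Q$. We have $w'=w$ if and only if the coset $u\cdot tU(\ZZ_p)t^{-1}$ meets $w^{-1}Qw$.
\end{lem}

\begin{proof}
The point $Qwut$ lies in the Schubert cell of $w$, so its reduction lies in the closure of that cell. This gives $w'\le w$. Write $u=u_1u_2$ with $u_1\in U\cap w^{-1}Qw$ and $u_2\in U\cap w^{-1}\overline Nw$, where $\overline N$ is opposite to $N$. Then $Qwut=Qw\cdot t^{-1}u_2t$. This reduces into the cell of $w$ exactly when $t^{-1}u_2t$ is integral.
\end{proof}

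\section{Triangulations in families}\label{tri}

Fix $v\mid p$. Let $\rho$ be an $m$-dimensional representation of $\Gal_{F_v}$ and $\delta=(\delta_1,\dots,\delta_m)$ a list of characters of $F_v^\times$.

\begin{df}
We call $\delta$ a \emph{weak parameter} of $\rho$ if the Sen weights of $\rho$ are those of the $\delta_i$, and $\bD(\rho)$ has a triangulation with parameter $\delta'$ such that every $\delta_1\cdots\delta_i/\delta'_1\cdots\delta'_i$ is effective.

A \emph{$\delta$-chain} for $\rho$ is a chain of $(\varphi,\Gamma)$-submodules $0=\bD_0\subset\dots\subset\bD_m=\bD(\rho)$, not necessarily saturated, such that $\bD_i$ has the Sen weights of $\delta_1,\dots,\delta_i$ and $(\bD_i/\bD_{i-1})[1/\bt]\simeq\cR(\delta_i)[1/\bt]$.
\end{df}

Theorem \ref{main} says that $\delta_{x,v}$ is a weak parameter of $\rho_x$. Chains have the advantage that they pass to direct summands.

\begin{lem}\label{chains}
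Suppose that $\rho$ has a $\delta$-chain.
\begin{enumerate}
\item The list $\delta$ is a weak parameter of $\rho$.
\item Let $\rho=\rho_1\oplus\rho_2$ and $J\subset\{1,\dots,m\}$. Suppose that, for each $\tau$, the $\tau$-weights of $\rho_1$ and of the $\delta_j$ with $j\in J$ are incongruent modulo $\ZZ$ to those of $\rho_2$ and of the $\delta_j$ with $j\notin J$. Then $\rho_1$ has a $(\delta_j)_{j\in J}$-chain.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The saturations of the $\bD_i$ form a triangulation, with a parameter $\delta'$ such that each $\delta_i/\delta'_i$ is algebraic. Since $\det\bD_i\subset\cR(\delta'_1\cdots\delta'_i)$, the weights of $\delta_1\cdots\delta_i/\delta'_1\cdots\delta'_i$ are nonnegative.

(2) Put $\mathbf E_i=\bD_i\cap\bD(\rho_1)$, so that $\bD_i/\mathbf E_i\subset\bD(\rho_2)$. The Sen weights of a submodule are congruent modulo $\ZZ$ to Sen weights of the ambient module. Hence the Sen weights of $\mathbf E_i$ are exactly those of the $\delta_j$ with $j\in J$ and $j\le i$. In particular the rank of $\mathbf E_i$ jumps exactly at $i\in J$. There $(\mathbf E_i/\mathbf E_{i-1})[1/\bt]$ is a nonzero submodule of $\cR(\delta_i)[1/\bt]$, and so equals it. For $i\notin J$, the modules $\mathbf E_{i-1}\subset\mathbf E_i$ have the same Sen weights, hence the same determinant, and are equal.
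\end{proof}

A triangulation is \emph{strict} if each step is the only one possible with the given parameter \cite[\S6.3]{KPX14}. This is automatic when no $\delta_i/\delta_j$ with $i\ne j$ is algebraic.

\begin{thm}[{\cite[Cor.~6.3.10]{KPX14}}]\label{KPX}
Let $\bD$ be a $(\varphi,\Gamma)$-module over a reduced rigid space $X$, and let $\delta$ be a list of characters with values in $\sO(X)^\times$. Suppose that $\bD_z$ is strictly trianguline with parameter $\delta_z$ for a Zariski dense set of $z$. After pullback along a proper birational map, $\bD$ has a filtration by stable coherent submodules with the following properties.
\begin{enumerate}
\item Locally, the $i$-th graded piece embeds in $\cR(\delta_i)$ with cokernel killed by a power of $\bt$.
\item Outside a nowhere dense Zariski closed subset, the filtration specializes to a strict triangulation with parameter $\delta_z$.
\end{enumerate}
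\end{thm}

\begin{prop}\label{interp}
Let $Z$ be a reduced irreducible rigid space with a continuous $m$-dimensional pseudocharacter of $\Gal_F$ and a list $\delta$ of characters $F_v^\times\to\sO(Z)^\times$. Write $\rho_z$ for the semisimple representation at $z$. Call $z$ \emph{good} if $\rho_z|_{\Gal_{F_v}}$ is strictly trianguline with parameter $\delta_z$. If the good points are Zariski dense in some nonempty affinoid open, then $\rho_z|_{\Gal_{F_v}}$ has a $\delta_z$-chain for every $z\in Z$.
\end{prop}

\begin{proof}
We may assume that $Z$ is normal and of positive dimension. Let $V\subset Z$ be a connected affinoid open. By \cite[Lem.~7.8.11]{BC09} there is a proper, generically finite surjection $V'\to V$, with $V'$ reduced and irreducible, over which the pseudocharacter is the trace of a representation on a vector bundle. Its fibres are semisimple on a dense Zariski open subset.

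If the good points are dense in $V$, we can apply Theorem \ref{KPX} over $V'$. It follows that all points of $V$ outside a proper Zariski closed subset are good. They are then dense in every connected affinoid open meeting $V$. Since $Z$ is connected, the conclusion holds for every $V$.

Given $z$, choose a smooth affinoid curve $C$ mapping to some $V'$, with a point $z_0$ over $z$, such that all but finitely many points of $C$ are good and have semisimple fibre. Shrink $C$ so that a function $s$ cuts out $z_0$ and the representation is given by matrices. We arrange that modulo $s$ they are block upper triangular, with irreducible diagonal blocks. Adjoin $s^{1/m}$ and conjugate so as to multiply the block $(i,j)$ by $s^{(j-i)/m}$. The fibre at $z_0$ becomes block diagonal, so it is $\rho_z$. We again write $s$ for a uniformizer at $z_0$.

Apply Theorem \ref{KPX} to $C$, where the birational map is an isomorphism. By descending induction, each step $\mathrm{Fil}_i$ is the kernel of a map of vector bundles on the product of $C$ with an annulus. This is a smooth surface, so $\mathrm{Fil}_i$ is a vector bundle and thus a family of $(\varphi,\Gamma)$-modules. Its Sen weights are those of $\delta_1,\dots,\delta_i$ at almost all points, hence at all points. The graded pieces have no $s$-torsion. Therefore the modules $\mathrm{Fil}_i/s\,\mathrm{Fil}_i$ form a $\delta_z$-chain.
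\end{proof}

\begin{prop}\label{famtri}
Let $H$ be $\tG$, or $\Res_{F/\QQ}\GL_2$ with $F$ totally real. Every point $z$ of a cuspidal family for $H$ is matched by a semisimple representation $\rho_z$, and $\rho_z|_{\Gal_{F_v}}$ has a $\delta_{z,v}$-chain.
\end{prop}

\begin{proof}
Let $z$ be an $R$-regular cuspidal point of the affinoid in Definition \ref{cuspfam}, coming from $\pi$. Write its parameter at $v$ as
\[
\delta_i=\chi_i\prod_\tau\tau^{-h_{\tau,i}},\qquad\chi_i\text{ smooth},\qquad h_{\tau,i+1}-h_{\tau,i}>R.
\]
The valuations of the $\delta_i(\varpi)$ are bounded on the affinoid. For $R$ large, the valuations of the $\chi_i(\varpi)$ are therefore far apart. The eigenvalues of the $U_t$ give a character of the Jacquet module of $\pi_v$. So $\pi_v$ is a constituent of the principal series with parameters $\chi_i$, and this principal series is irreducible. It is unramified if $H=\tG$.

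There is a Galois representation $\rho_z$ matching $z$; for $\tG$ see \cite[\S V.1]{Sch15}. At $v$ it is de Rham with Hodge--Tate weights $h_{\tau,i}$, and its Weil--Deligne representation has semisimplification $\bigoplus\chi_i$. This follows from \cite{Art13,Mok15,BLGGT} for $\tG$ and from \cite{Ski09} for $\GL_2$. The monodromy vanishes because of the valuations of the $\chi_i(\varpi)$.

The ordering of the $\chi_i$ defines a triangulation with parameter $\delta'_i=\chi_i\prod\tau^{-h_{\tau,s_\tau(i)}}$, for some permutations $s_\tau$. As $\bD(\rho_z)$ is \'etale, each $(\delta'_1\cdots\delta'_i)(\varpi)$ has nonnegative valuation. For $R$ large this forces all $s_\tau=1$. The triangulation is strict because the $\chi_i$ are distinct.

The spherical Hecke operators are bounded by $1$ on $\sE_H$. The traces of these $\rho_z$ therefore interpolate to a pseudocharacter on the family \cite[Prop.~7.1.1]{Che04}. Now apply Proposition \ref{interp}.
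\end{proof}

\section{$N$ cohomology and the Borel--Serre boundary}\label{bs}

\begin{thm}\label{boundary}
Let $x$ be a boundary point of $\sE$. There exist a proper standard parabolic $Q=MN$ of $G$, an element $w\in W^Q$, and a point $y\in\sE_M$ of some tame level, such that $x'=\Eis_w(y)$ has the following properties.
\begin{enumerate}
\item The spherical eigenvalues of $x$ and $x'$ agree.
\item $\delta_x=\beta\,\delta_{x'}$ for a product $\beta$ of positive roots.
\item For every $\tau$, the $\tau$-weights of $\delta_x$ and $\delta_{x'}$ agree up to order.
\end{enumerate}
\end{thm}

Step 2 of the proof is a variant for nilpotent groups of the Koszul comparison in \cite[\S8]{Fu}. The weight inequality in Step 3 is the one used in \cite[\S9]{Fu}.

\begin{proof}
Let $\lambda$ be the weight of $x$.

\emph{Step 1: reduction to one stratum.}
Take $K_p=I$. The cohomology of $\partial X_K$ is the abutment of a Hecke equivariant spectral sequence, whose terms are the cohomology groups of the strata attached to proper standard parabolics. So $x$ occurs in the stratum of some $Q$. This stratum is a disjoint union of locally symmetric spaces for $Q$, indexed by $Q(\Ad_f)\backslash G(\Ad_f)/K$. At $p$ the double cosets are represented by $W^Q$.

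The spherical operators preserve this decomposition. By Lemma \ref{orbits}, the $U_t$ are triangular for the Bruhat order, and their diagonal terms are Hecke operators for $Q$. Hence $x$ occurs in $H^*(X^Q,V)$ for some $w\in W^Q$. Here $X^Q$ is a locally symmetric space for $Q$ with level $Q(\QQ_p)\cap wK_pw^{-1}$ at $p$, and $V$ is $\Ind_\lambda(Y)$ conjugated by $w$. The operator $U_t$ acts by \eqref{Ut}, with $t$ and $U$ replaced by $t'=wtw^{-1}$ and $Q\cap wUw^{-1}$. After shrinking the tame level, the level is a semidirect product $K_M\ltimes K_N$. Then $X^Q$ fibres over a locally symmetric space $X^M$ for $M$, with fibres $\Gamma_N\backslash N(\RR)$.

The proof of Lemma \ref{shrink} applies to $X^Q$, so we may choose $K_p$ and $Y$. Fix a large integer $s$. For $s'\ge s$, let $\mathbf G_{s'}\subset G^\an=\prod_\tau\GL_n^\an$ be the subgroup defined by
\[
|(g-1)_{ij}|\le|p|^{s'+(s+2)(i-j)}.
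\]
It is a conjugate of a principal congruence subgroup. Take $Y=\Ubar^\an\cap\mathbf G_s$, so that $\mathbf G_s$ acts analytically on $\Ind_\lambda(Y)$. As $U(\ZZ_p)\subset\mathbf G_{s+2}$, we can take $K_p\subset T(\ZZ_p)\mathbf G_{s+2}$.

\emph{Step 2: passage to the Lie algebra $\frakn$ of $N$.}
Put $\mathbf N=\bigcup_{s'>s}(N^\an\cap w\mathbf G_{s'}w^{-1})$. This group is an open polydisc and acts analytically on $V$. We have maps of complexes
\[
V\longrightarrow\Omega^\bullet(\mathbf N)\widehat\otimes V\longleftarrow\textstyle\bigwedge^\bullet\frakn^*\otimes V.
\]
The first is a quasi-isomorphism by the Poincar\'e lemma. The second is the inclusion of the $\mathbf N$-invariant forms. Both are equivariant for $K_M\ltimes K_N$, where $K_N$ acts trivially on the right. Both commute with $t'$ after restriction to $\mathbf N\cap t'\mathbf Nt'^{-1}$. We obtain a map
\begin{equation}\label{vanest}
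H^*(X^M,\textstyle\bigwedge^\bullet\frakn^*\otimes V)\longrightarrow H^*(X^Q,V).
\end{equation}
It is Hecke equivariant when $\TT_G$ acts on the left through \eqref{heckemap}, because $N$ contributes $|\sigma_w(t')|_p^{-1}$ cosets to \eqref{Ut}.

We claim that \eqref{vanest} is an isomorphism. Trivialize $\Omega^i(\mathbf N)\widehat\otimes V$ by invariant forms. It then suffices to show that $R\Gamma(\Gamma_N,\sO(\mathbf N)\widehat\otimes V')=V'$ for any Fr\'echet space $V'$ with trivial action.

Filtering $N$ by block diagonals and using Hochschild--Serre, we reduce to $\ZZ^r$ acting by translations on an $r$-dimensional open polydisc. A basis $\gamma_1,\dots,\gamma_r$ spans the tangent space and lies in the closed polydisc of relative radius $|p|^2$. Let $\partial_i$ be the derivative along $\gamma_i$. On closed polydiscs of relative radius at least $|p|^{1/2}$, we have $\|\partial_i\|\le|p|^{3/2}$. Hence
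\[
\gamma_i-1=\partial_i\sum_{j\ge0}\frac{\partial_i^j}{(j+1)!},
\]
and the sum is invertible. So the Koszul complex of the $\gamma_i-1$ is isomorphic to the de Rham complex. The claim follows from the Poincar\'e lemma.

\emph{Step 3: the point $y$.}
Let $Z(\frakm)$ be the centre of the enveloping algebra of $M$. It acts on $\bigwedge^\bullet\frakn^*\otimes V$ and commutes with the Hecke operators of $M$. The localization at $x$ of the left side of \eqref{vanest} is nonzero and finite-dimensional. Choose a simultaneous eigenvalue on it for the $U_{t'}$, the spherical operators of $M$, and $Z(\frakm)$. It occurs in $H^*(X^M,\bigwedge^i\frakn^*\otimes V)$ for some $i$.

Let $\mathcal I$ be the ideal of $Y_M=M^\an\cap wYw^{-1}$ in $\sO(wYw^{-1})$. For $t\in T^{++}$, the norm of $t'$ on $\mathcal I^jV$ tends to $0$ as $j\to\infty$. The same is then true of $U_{t'}$ on a finite cochain complex with coefficients in $\bigwedge^i\frakn^*\otimes\mathcal I^jV$. So our eigenvalue does not occur there for large $j$, and it occurs for some coefficient module $\bigwedge^i\frakn^*\otimes\mathcal I^jV/\mathcal I^{j+1}V$.

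This module consists of the sections over $Y_M$ of a homogeneous vector bundle on the flag variety of $M$, twisted by $w\lambda$. Filtering its fibre by characters of the Borel subgroup of $M$, we find our eigenvalue in some $H^*(X^M,\Ind_\mu(Y_M))$. This defines the point $y$, of weight $\mu$.

The weights in the fibre of $\mathcal I^j/\mathcal I^{j+1}$ are sums of roots $w\alpha$ with $\alpha>0$. A weight of $\bigwedge^i\frakn^*$ is minus a sum of distinct roots of $N$, so it is $-\sigma_w$ plus a sum of such roots $w\alpha$. Therefore $\mu\sigma_w=w(\lambda\beta)$ for a product $\beta$ of positive roots. Thus $x'$ has the same Hecke eigenvalues as $x$, and weight $\lambda\beta$. This proves (1) and (2).

The infinitesimal character of $\Ind_\lambda$ is $d\lambda-\varrho$, and that of $\Ind_\mu$ is $d\mu-\varrho_M$. Our eigenvalue also occurs in some $H^*(X^M,H^j(\frakn,V))$. By the theorem of Casselman and Osborne \cite{CO}, $d\mu-\varrho_M+\varrho_N$ is conjugate to $d\lambda-\varrho$ under the absolute Weyl group. By \eqref{sigma} it equals $w(d\lambda+\beta-\varrho)$. This proves (3).
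\end{proof}

\section{Higher Coleman theory}\label{hc}

From now on $n\ge2$. Let $G^*\supset\tG$ be the group of similitudes with multiplier in $\mathbb G_m$. It has a Shimura datum of PEL type, and it is quasi-split over $\QQ_p$. The Hodge--Tate period map $\pi_{\mathrm{HT}}$ takes values in $P\backslash\tG$. The Levi factor of the Siegel parabolic $P^*\subset G^*$ is $G\times\mathbb G_m$. We take all weights to be trivial on $\mathbb G_m$, and use only the Hecke operators in $\TT_{\tG}$.

Let $K^*$ be a level that is of Iwahori type at $p$ and has the same principal tame level as $K$. Let $S$ be a smooth projective toroidal compactification of the Shimura variety, viewed as an adic space over $k$. Let $D$ be its reduced boundary.

Fix $w\in W^P$ and put $q=l(w)$. Let $\kappa:T(\QQ_p)\to A^\times$ be a weight for $G$, and take $K^*_p$ small enough in terms of $\kappa$. We recall two constructions from \cite[\S\S4--6]{BP}.

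The first is a pair of supports, an open $\cU\subset S$ and a closed $\cZ\subset S$, both pulled back by $\pi_{\mathrm{HT}}$. The correspondences $U_t$ preserve $\cU$ and the complement of $\cZ$. The set $\cU\cap\cZ$ contains the preimage of $PwK_p^*$, and every $\QQ_p$-point in its image lies in $PwI$.

The second is a Banach sheaf $\cV_\kappa$ on a neighbourhood of $\cU\cap\cZ$. Consider the torsor of frames of the Lie algebra of the universal semi-abelian scheme. The Hodge--Tate filtration and the level structure, translated by $w^{-1}$, single out an open set of frames. This is a reduction of the torsor to an analytic neighbourhood of a subgroup of Iwahori type in the Levi. The sheaf $\cV_\kappa$ is associated with this reduction and the representation $\Ind_\kappa$. Locally it is a projective Banach module, so tensoring with it is exact on coherent sheaves.

We write
\[
H^i_{w,\cusp}(A),\qquad H^i_w(A),\qquad H^i_{w,\partial}(A)
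\]
for $H^i_{\cU\cap\cZ}(\cU,-)$ applied to $\cV_\kappa(-D)$, $\cV_\kappa$ and $\cV_\kappa|_D$ respectively. The pullback and trace maps defining the Hecke operators preserve the ideal of the reduced boundary. So $\TT_{\tG}$ acts on all three groups, compatibly with the long exact sequence.

We let $U_t$ act on the coefficients through the element $wtw^{-1}$ acting on $\Ind_\kappa$. For algebraic $\kappa$ this is the usual double coset operator. Eigenvalues on these groups are regarded as systems for $\tG$ of weight $\lambda=w^{-1}(\kappa\sigma_w)$. In the notation of \cite{BP}, this is the $+$ theory of weight $\nu=\lambda^{-1}$, up to a rescaling of the $U_t$.

\begin{thm}[Boxer--Pilloni]\label{BPthm}
\leavevmode
\begin{enumerate}
\item Locally on weight space, the complexes computing $H^*_{w,\cusp}$ and $H^*_w$ have slope decompositions. Their parts of slope at most $h$ are perfect complexes, compatible with base change, and their cohomology glues to coherent sheaves on an eigenvariety over $\sW$.
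\item In every weight, the finite slope part of $H^i_w(k)$ vanishes for $i<q$, and that of $H^i_{w,\cusp}(k)$ vanishes for $i>q$.
\item Let $\lambda$ be algebraic and $R$-regular, with $R$ large in terms of $h$. Let $\mathcal F_\kappa$ be the automorphic vector bundle attached to the representation of $G$ of lowest weight $\kappa$. In slope at most $h$, the map $H^i_{w,\cusp}(k)\to H^i_w(k)$ is identified with $H^i(S,\mathcal F_\kappa(-D))\to H^i(S,\mathcal F_\kappa)$.
\end{enumerate}
\end{thm}

See \cite[Thms.~1.2.1 and 1.3.2, \S1.4]{BP} for the statements, and \cite[\S6]{BP} for the proofs with locally analytic coefficients.

By (1) and (2), the bounded slope complexes in families are locally represented by free modules, in degrees at least $q$ for $H^*_w$ and in degrees at most $q$ for $H^*_{w,\cusp}$. Thus (2) holds for every $A$. Moreover, if $A$ is the algebra of a polydisc, the bounded slope parts of $H^q_w(A)$ are torsion-free over $A$. Let $\sE_w$ be the eigenvariety defined by
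\[
\overline H{}^q_w=\operatorname{im}(H^q_{w,\cusp}\to H^q_w).
\]

\begin{prop}\label{Ew}
Every irreducible component $Z$ of $\sE_w$ has dimension $\dim\sW$, and is a cuspidal family in $\sE_{\tG}$.
\end{prop}

\begin{proof}
The first assertion holds because $\overline H{}^q_w$ is torsion-free. Algebraic weights are Zariski dense in every component of $\sW$, so $Z$ has a point of algebraic weight. Take an affinoid neighbourhood of it whose components are finite and surjective over a polydisc $\Omega$. Slopes are bounded there, and the $R$-regular algebraic weights are Zariski dense in $\Omega$ for every $R$.

Over a dense Zariski open subset of $\Omega$, the formation of $\overline H{}^q_w$ in bounded slope commutes with specialization. By Theorem \ref{BPthm}(3), the points over its very regular weights occur in interior coherent cohomology. They come from square-integrable automorphic forms on $G^*$ \cite{Har90}. By regularity these forms are in the discrete series at infinity, with infinitesimal character $\lambda-\varrho$, and hence are cuspidal \cite{Wal84}.

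Some translate of such a form by an element $\operatorname{diag}(1_n,\nu1_n)$, with $\nu\in\widehat\ZZ^\times$, has nonzero restriction to $\tG(\Ad)$. The restriction has the same level and the same $\TT_{\tG}$-eigenvalues. It therefore gives a class in the cuspidal Betti cohomology of $\tG$ of weight $\lambda$. By the control theorem it defines a point of $\sE_{\tG}$.

Both $\sE_w$ and $\sE_{\tG}$ are closed in the eigenvariety of the direct sum of their defining sheaves. Since a Zariski dense subset of $Z$ lies in $\sE_{\tG}$, so does $Z$.
\end{proof}

\section{Constant terms at the toroidal boundary}\label{ct}

We keep the notation of \S\ref{hc}. Put $K=G(\Ad_f)\cap wK^*w^{-1}$. Its component at $p$ is of Iwahori type, since $w\in W^P$.

\begin{prop}\label{constant}
There are $A$-linear maps
\[
H^i_c(X_K,\Ind_\kappa)\xrightarrow{\ \iota\ }H^i_{w,\partial}(A)\xrightarrow{\ \ct\ }H^i(X_K,\Ind_\kappa)
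\]
whose composite is the natural map. The map $\ct$ is $\TT_{\tG}$-equivariant, for the action \eqref{heckemap} on the target.
\end{prop}

We first describe the relevant part of $D$; see \cite{Lan13} for the boundary charts. Let $\cC$ be the cone of totally positive definite symmetric, resp.\ Hermitian, $n\times n$ matrices. Choose representatives $g$ for $G(\QQ)\backslash G(\Ad_f)/K$ with $g_p=1$. Then
\[
X_K=\coprod_g\Gamma_g\backslash\cC/\RR_{>0},\qquad\Gamma_g=G(\QQ)\cap gKg^{-1}.
\]
The zero-dimensional cusps of the minimal compactification are indexed by $P^*(\QQ)_+\backslash G^*(\Ad_f)/K^*$, where the subscript means positive multiplier. The elements $gw$ give distinct cusps. Let $S_g\subset S$ be the reduced fibre over $gw$, and put $S_0=\coprod S_g$.

The completion of $S$ along $S_g$ is the quotient by $\Gamma_g$ of the completion of a torus embedding. Its fan $\Sigma$ decomposes the rational closure of $\cC$. In particular $S_g=\Gamma_g\backslash\widetilde S_g$, where $\widetilde S_g$ is the union of the orbits of the cones that meet $\cC$.

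The cohomology groups of \S\ref{hc} do not depend on the fans, so we replace the fans by their barycentric subdivisions. Then $D$ has simple normal crossings, and a cone meets $\cC$ exactly when one of its rays lies in $\cC$. Let $\Sigma^+$ be the set of these cones, and let $\Sigma^\circ$ be the subset of cones with all their rays in $\cC$. We now have an equality of divisors $D=S_0+D'$. For $\sigma\in\Sigma^+$, the closed stratum $D_\sigma$ is a smooth projective toric variety, embedded in $S_g$.

\begin{lem}\label{flat}
We have $S_0\subset\cU\cap\cZ$. The pullback of $\cV_\kappa$ to $\widetilde S_g$ is $\sO\widehat\otimes\Ind_\kappa$, with $\Gamma_g$ acting diagonally. A map of boundary charts induced by an element of $P(\QQ)$ acts on these trivializations through its image in $G(\QQ)$.
\end{lem}

\begin{proof}
On the chart at $gw$, the degenerating abelian variety is the quotient of a split torus by a lattice of periods. The cocharacter group of the torus is a lattice in the standard Lagrangian subspace, and the level structure is the standard one translated by $gw$.

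The Hodge--Tate filtration of such a degeneration is given by the Tate module of the torus. After a choice of generator of $\ZZ_p(1)$, its identification with the Lie algebra is induced by the identity of the cocharacter group; see \cite{PS16} and \cite[\S4]{BP}. Hence $\pi_{\mathrm{HT}}$ maps $S_g$ to $PwK_p^*$. Moreover, the frame of the Lie algebra given by the standard basis of the Lagrangian belongs to the reduction defining $\cV_\kappa$. This frame is defined on all of $\widetilde S_g$, and $P(\QQ)$ moves it through its action on the Lagrangian.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constant}]
Order the components of $D$. The structure sheaf of a divisor with simple normal crossings is resolved by the structure sheaves of its closed strata. For $\sO_{S_0}$, the terms are the $\sO_{D_\sigma}$ with $\sigma\in\Gamma_g\backslash\Sigma^\circ$. For
\[
\sO_{S_0}(-D')=\ker(\sO_D\to\sO_{D'}),
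\]
the terms are the $\sO_{D_\sigma}$ with $\sigma\in\Gamma_g\backslash\Sigma^+$. In both cases $\sigma$ sits in degree $\dim\sigma-1$. The inclusion $\sO_{S_0}(-D')\to\sO_{S_0}$ corresponds to the projection onto the terms indexed by $\Sigma^\circ$.

Tensor these resolutions with $\cV_\kappa$. By Lemma \ref{flat}, its restriction to $D_\sigma$ is $\sO\widehat\otimes\Ind_\kappa$. We have $R\Gamma(D_\sigma,\sO)=k$, and an exact complex of Banach spaces remains exact after completed tensor product. Hence $R\Gamma(D_\sigma,\cV_\kappa)=\Ind_\kappa$.

The cones in $\Sigma^+$ decompose $X_K$ into finitely many open simplices. The resolution of $\sO_{S_0}(-D')$ thus yields the cellular complex computing $H^*_c(X_K,\Ind_\kappa)$. The cones in $\Sigma^\circ$ form a compact subcomplex of $X_K$. It is a deformation retract: move each point linearly to the face spanned by the rays in $\cC$. So the resolution of $\sO_{S_0}$ yields a complex computing $H^*(X_K,\Ind_\kappa)$. We obtain isomorphisms
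\[
H^i(S_0,\cV_\kappa(-D'))\simeq H^i_c(X_K,\Ind_\kappa),\qquad H^i(S_0,\cV_\kappa)\simeq H^i(X_K,\Ind_\kappa),
\]
compatible with the natural maps. Since $S_0\subset\cU\cap\cZ$, the maps $\sO_{S_0}(-D')\to\sO_D\to\sO_{S_0}$ induce $\iota$ and $\ct$, with the stated composite.

It remains to prove equivariance. The isomorphism $H^i(\Gamma_g,\Ind_\kappa)\simeq H^i(S_g,\cV_\kappa)$ is the edge map of the covering $\widetilde S_g\to S_g$. By Lemma \ref{flat}, it commutes with pullback under changes of level and fan, and under Hecke translations. The unipotent radical of $P$ acts trivially, by strong approximation.

After pullback to a finer level, a Hecke operator is the sum of the translations by its coset representatives. Pullback is injective on $H^i(X_K,\Ind_\kappa)$, so we may compute with this sum. Away from $p$, the Iwasawa decomposition lets us choose the representatives in $P$. This gives the unnormalized Satake transform.

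For $U_t$, the term indexed by $u$ is the constant term at the cusp $gwut$. If $wut\notin P(\QQ_p)wI$, the fibre over this cusp lies in $\cU\setminus\cZ$, and the term is zero. By Lemma \ref{orbits}, the other terms are indexed by the cosets of
\[
t'(P\cap wUw^{-1})(\ZZ_p)t'^{-1}\quad\text{in}\quad(P\cap wUw^{-1})(\ZZ_p),\qquad t'=wtw^{-1}.
\]
The unipotent radical of $P$ contributes the factor $|\sigma_w(t')|_p^{-1}$, and the Levi contributes $U_{t'}$. This is \eqref{heckemap}.
\end{proof}

\section{Transfer to $\tG$ and the main theorem}\label{proofs}

By a \emph{line} through a weight we mean a small disc centred at that weight, cut out by linear equations in polydisc coordinates on $\sW$. We write $A_1$ for its affinoid algebra and $s\in A_1$ for its coordinate.

\begin{prop}\label{key}
Let $x\in\sE$ be a point outside the boundary, let $w\in W^P$, and put $q=l(w)$. Suppose that $H^q(X_K,\Ind_{A_1})_x$ has nonzero $s$-torsion for some line through the weight of $x$. Then $\widetilde x=\Eis_w(x)$ is a point of $\sE_w$.
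\end{prop}

\begin{proof}
Let $A$ be the algebra of a polydisc neighbourhood of the weight of $x$ in $\sW$, with $A_1$ as a quotient. By Lemma \ref{shrink} we may use the level and domain of \S\ref{ct}.

Since $x$ is not a boundary point, Nakayama's lemma gives $H^*(\partial X_K,\Ind_{A_1})_x=0$. So there is a class $b\in H^q_c(X_K,\Ind_{A_1})$ with $sb=0$ whose image in $H^q(X_K,\Ind_{A_1})_x$ is nonzero. By Proposition \ref{constant}, the class $\iota(b)$ is nonzero in $H^q_{w,\partial}(A_1)_{\widetilde x}$.

After localization at $\widetilde x$, cuspidal cohomology vanishes above degree $q$. Hence the sequence
\[
H^q_{w,\cusp}(A_1)_{\widetilde x}\to H^q_w(A_1)_{\widetilde x}\to H^q_{w,\partial}(A_1)_{\widetilde x}\to0
\]
is exact, and $H^q_{w,\cusp}(A)_{\widetilde x}\to H^q_{w,\cusp}(A_1)_{\widetilde x}$ is surjective.

Lift $\iota(b)$ to $E\in H^q_w(A_1)_{\widetilde x}$. Then $sE$ vanishes on the boundary, so it is the image of some $\Phi\in H^q_{w,\cusp}(A)_{\widetilde x}$. The module $H^q_w(A_1)_{\widetilde x}$ is torsion-free and $E\ne0$, so $sE\neq0$. Therefore $\Phi$ has nonzero image in $H^q_w(A)_{\widetilde x}$. This says that $\overline H{}^q_w(A)_{\widetilde x}\ne0$.
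\end{proof}

\begin{prop}\label{dichotomy}
Let $n\ge2$, and let $x\in\sE$ be a point outside the boundary. At least one of the following holds.
\begin{enumerate}
\item $\Eis_w(x)\in\sE_w$ for some $w\in W^P$.
\item $n=2$, the field $F$ is totally real, and a twist of $x$ lies on a cuspidal family in $\sE$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda$ be the weight of $x$. Central elements act trivially on cohomology, so $\lambda$ is trivial on $\mathcal O_F^\times\cap K$. Consider the weights that agree with $\lambda$ on the centre, and let $\sV$ be their connected component through $\lambda$. It is an open polydisc. Let $A_0$ be the algebra of a small polydisc around $\lambda$ in $\sV$.

\emph{Suppose that $H^*(X_K,\Ind_{A_0})_x$ is killed by some nonzero $f\in A_0$.} Choose a line in $\sV$ through $\lambda$ on which $f$ does not vanish identically. By the Koszul spectral sequence, a power of $f$ kills $H^*(X_K,\Ind_{A_1})_x$. This module is nonzero because $x$ occurs in weight $\lambda$. So it has nonzero $s$-torsion.

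By Lemma \ref{units}, there is such torsion in $d$ consecutive degrees. One of these degrees is a multiple $dm$ of $d$. Put $e=n(n+1)/2$ in the symplectic case and $e=n^2$ in the unitary case. Then $\dim X_K=de-1$, so $0\le m<e$. At each $p$-adic place of $F^+$, the Kostant representatives of the split group have all lengths from $0$ to $e$. Choose one of length $m$ at each place. This gives $w\in W^P$ with $l(w)=dm$, and Proposition \ref{key} yields (1).

\emph{Suppose that there is no such $f$.} Then $x$ lies on an irreducible component $Z$ of the eigenvariety over $\sV$ with $\dim Z=\dim\sV$.

By class field theory, the restriction of $\lambda$ to the centre agrees on an open subgroup with a character of the Galois group of the composite of the $\ZZ_p$-extensions of $F$. Such a character has an $n$-th root. After twisting by this root, we may assume that $\lambda$ has finite order on the centre. Then $\sV$ contains a character of finite order. Its products with the algebraic weights trivial on the centre are Zariski dense in $\sV$, and the $R$-regular ones accumulate at each of them.

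Since $x\in Z$, the boundary points form a proper closed subset of $Z$. So there is an affinoid open of $Z$ in which the points outside the boundary having such $R$-regular weights are Zariski dense. By the control theorem they occur in classical interior cohomology. In regular weight, interior cohomology is tempered at infinity and therefore cuspidal \cite{Wal84}. Thus $Z$ is a cuspidal family.

By Clozel's purity lemma \cite[Lem.~4.9]{Clo90}, the algebraic parts $\mu$ of these weights satisfy $\mu_{\tau,i}+\mu_{\tau c,n+1-i}=0$. These parts are Zariski dense among all $\mu$ with $\sum_i\mu_{\tau,i}=0$ for every $\tau$. This is possible only if $n=2$ and $\tau c=\tau$ for all $\tau$, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Case (2) of Proposition \ref{dichotomy} is excluded by the hypothesis. So $\Eis_w(x)\in\sE_w$ for some $w$, and Proposition \ref{Ew} applies.
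\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $n$, for all tame levels, that $x$ is matched by a semisimple $\rho_x$ having $\delta_{x,v}$ as a weak parameter. This statement is invariant under twisting. For $n=1$, the point $x$ is a continuous idele class character with component $a\lambda^{-1}$ at $p$, and we use class field theory.

Suppose that $x$ is a boundary point. Take $y=(y_j)$, $x'$ and $\beta$ as in Theorem \ref{boundary}. Then $\rho_x=\bigoplus\rho_{y_j}\eps^{-m_j}$ matches $x$. By shuffling the triangulations of the summands given by induction, we see that $\delta_{x',v}$ is a weak parameter of $\rho_x$. Multiplying by $\beta$ multiplies each partial product by an effective character. By Theorem \ref{boundary}(3), it also preserves the weights up to order. Hence $\delta_{x,v}$ is a weak parameter.

Suppose that $x$ is not a boundary point. The representation $\rho_x$ exists by \cite{Sch15} and \cite[\S5.4]{JN19}, applied to the dual system of Remark \ref{conventions}. Twist $x$ by $\exp(z\log\eps)$ for a small $z\in\ZZ_p$. This adds $z$ to the weights of the first summand in \eqref{rhotilde} and of the first list in \eqref{deltatilde}. It adds $0$ or $-z$ to all the other weights. For $z$ outside a countable set, the two groups of weights are then incongruent modulo $\ZZ$. We fix such a twist and apply Proposition \ref{dichotomy}.

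In case (2) we conclude by Proposition \ref{famtri} and Lemma \ref{chains}(1). In case (1), the system $\widetilde x=\Eis_w(x)$ lies on a cuspidal family, by Proposition \ref{Ew}. So $\rho_{\widetilde x}$ has a $\delta_{\widetilde x,v}$-chain, by Proposition \ref{famtri}. By Chebotarev's theorem, $\rho_{\widetilde x}$ is the representation \eqref{rhotilde} built from $\rho_x$. Lemma \ref{chains}(2) gives a chain for its first summand. After untwisting, this is a $\delta_{x,v}$-chain for $\rho_x$. Lemma \ref{chains}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periods}]
By Theorem \ref{main} we have inclusions
\[
\cR(\delta_{v,1}\cdots\delta_{v,i})\subset\cR(\delta'_1\cdots\delta'_i)\subset\bD(\textstyle\bigwedge^i\rho_x).
\]
After twisting by $\psi_i^{-1}$, the module on the left is unramified. It therefore contains a nonzero $\Gamma$-invariant eigenvector for $\varphi^f$, with the stated eigenvalue. Such a vector lies in $D^+_{\mathrm{cris}}$ \cite[\S3]{Ber02}. This proves (1).

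For (2), each $(\delta'_1\cdots\delta'_i)(\varpi)$ has nonnegative valuation, so all $k_{\tau,i}$ vanish. The triangulation then consists of \'etale submodules, and these correspond to subrepresentations.
\end{proof}

\begin{rem}\label{conventions}
Hansen uses cohomology with coefficients in distribution modules, and divides by the identity component of $K_\infty$. By Poincar\'e duality, the dual of any of his systems occurs in compactly supported cohomology with coefficients in some $\Ind_\lambda$. After a twist by a character of finite order, which fixes the signs at the real places, it is a point of $\sE$. Duality replaces $(\rho,(\delta_i)_i)$ by $(\rho^\vee\eps^{1-n},(\delta_{n+1-i}^{-1}\eps^{1-n})_i)$, and this preserves weak parameters. So our results hold at all points of his eigenvariety.

His character $\delta_x$ agrees with \eqref{delta} once the units $\eps(\varpi)^{1-i}$ are absorbed into the normalization of the operators at $v$. These units equal $1$ when $F_v=\QQ_p$ and $\varpi=p$.
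\end{rem}

\begin{rem}
Our argument does not cover CM fields without the splitting hypothesis. The element $w$ must be rational over $\QQ_p$ for there to be cusps above it, and at a nonsplit place some lengths are missing. For example, let $n=2$ and let $F$ be imaginary quadratic with $p$ inert. The rational elements of $W^P$ have lengths $0,1,3,4$, while the torsion at a non-critical cuspidal point lies in degree $2$.
\end{rem}

\end{document}
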